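\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\veff}{\mathrm{veff}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Cor}{\mathrm{Cor}}
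\newcommand{\NAlg}{\mathrm{NAlg}}
\newcommand{\NSym}{\mathrm{NSym}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\NHH}{\mathrm{NHH}}
\newcommand{\NTC}{\mathrm{NTC}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\fil}{\mathrm{fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Nyg}{\mathcal{N}}
\newcommand{\Pri}{\widehat{\Delta}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\colim}{colim}

\title{Normed motivic spectra and prismatic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the motivic filtration of Bhatt--Morrow--Scholze on topological Hochschild homology is a slice filtration in the sense of Voevodsky. It arises from the tensor of a motivic Eilenberg--Mac Lane spectrum with $\Gm$ in normed spectra, and the slices of the $\Gm$-fixed points of this tensor give prismatic cohomology. As a consequence we prove motivic B\"okstedt periodicity at every prime $p$, over every scheme on which $p$ is invertible.
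\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The topological Hochschild homology of a commutative ring $A$ is the tensor $\THH(A)=S^1\otimes A$, formed in $\mathcal E_\infty$-rings. Much of what is known about it rests on one computation.

\begin{theorem}[B\"okstedt \cite{Bok}]\label{thm:classical}
We have $\pi_*\THH(\F_p)=\F_p[\mu]$ with $|\mu|=2$.
\end{theorem}

Starting from this, Bhatt, Morrow and Scholze \cite{BMS} filtered $p$-adic $\THH$ and its circle fixed points. The graded pieces are described by the Nygaard-completed prismatic cohomology $\Pri_A$, with its Nygaard filtration $\Nyg^{\ge\bullet}$ and its Breuil--Kisin twists $\{n\}$. An integral version $\fil^\bullet_\mot\THH(A)$ is due to Morin \cite{Mor} and Bhatt--Lurie \cite{BL}. These filtrations are called \emph{motivic} by analogy with the filtration on algebraic $K$-theory, which is the slice filtration of $\mathrm{KGL}$. The analogy cannot be made literal by representing $\THH$ in $\SH(S)$, because $\THH$ is not $\A^1$-invariant.

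Classically, Steinberger's computation of power operations leads to Mahowald's theorem, then to Theorem~\ref{thm:classical}, and from there to $p$-adic Hodge theory. Bachmann, Elmanto and Heller \cite{BEHa} took this chain as their motivation. They proved the motivic Steinberger theorem, with normed spectra \cite{BH} in the role of $\mathcal E_\infty$-rings. This paper establishes motivic forms of the last two links.

For a normed spectrum $R$ over $S$, let
\[ \NHH(R)=\Gm\odot R \]
be the tensor with $\Gm$ in normed spectra, as introduced in \cite{BBDO}. We apply this to the motivic Eilenberg--Mac Lane spectrum $HA$, so the ring $A$ enters as a ring of coefficients and is unrelated to the base $S$. The homotopy fixed points of $\Gm$ on $\NHH(R)$ are approximated by a tower $\NTC^-_j(R)$, $j\geq0$, indexed by the skeleta $\PP^j$ of $B\Gm$. Call a scheme \emph{good} if it is connected, noetherian, and essentially smooth over a field or a Dedekind domain. Our main result is the following.

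\begin{theorem}[see Theorems \ref{thm:slices} and \ref{thm:prismatic}]\label{thm:main}
Let $S$ be a good scheme and $A$ an animated commutative ring. Assume that every prime is invertible on $S$ or in $A$.
\begin{enumerate}
\item There are natural equivalences $s_n\NHH(HA)\simeq\Sigma^{0,n}H(\gr^n_\mot\THH(A))$.
\item If $S$ is the spectrum of a subfield of $\C$, then Betti realization takes the slice filtration to the motivic filtration:
\[ \re f_\bullet\NHH(HA)\simeq\fil^\bullet_\mot\THH(A). \]
\item We have $s_n\NTC_j^-(HA)\simeq\Sigma^{2n,n}H(C_{n,j})$ for natural complexes $C_{n,j}$. If $A$ is a $p$-complete quasisyntomic ring, then
\[ \lim_j\,(C_{n,j})^\wedge_p\simeq\Nyg^{\ge n}\Pri_A\{n\}. \]
In particular, the zeroth slices give the prismatic cohomology $\Pri_A$.
\end{enumerate}
\end{theorem}

The assumption is vacuous when $S$ has characteristic zero. Taking $A=\F_p$ leads to periodicity.

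\begin{theorem}[see Theorem \ref{thm:bokstedt}]\label{thm:intro-bokstedt}
Let $p$ be any prime and $S$ any scheme on which $p$ is invertible. Then $\NHH(H\F_p)$ is the free $\mathcal E_1$-$H\F_p$-algebra on a class $\mu$ of bidegree $(2,1)$. Thus
\[ \pi_{**}\NHH(H\F_p)=(\pi_{**}H\F_p)[\mu]. \]
\end{theorem}

In characteristic zero we also determine $\NHH(H\Z)$ (Corollary~\ref{cor:Z}), and we prove the analog of Theorem~\ref{thm:main}(2) for $\MGL$ and $\mathrm{kgl}$ (Example~\ref{ex:ku}). We do not construct a cyclotomic Frobenius, and we make no claim about $\NHH(H\F_p)$ in characteristic $p$.

\subsection{Earlier work}
Dundas, Hill, Ormsby and {\O}stv{\ae}r \cite{DHOO} computed the tensor of $H\F_p$ with the simplicial circle over algebraically closed fields, and found large families of $\tau$-torsion classes. Bachmann, Burklund, Dundas and {\O}stv{\ae}r \cite{BBDO} then proposed the normed $\Gm$-tensor. They constructed the class $\mu$ and proved Theorem~\ref{thm:intro-bokstedt} for $p=2$ over algebraically closed fields. Cranford \cite{Cra} obtained $2$-complete, $\MGL$-relative versions over $\C$. Both proofs compute with power operations modulo $\tau$. Ours uses neither power operations nor $\tau$. Like \cite{BBDO}, it takes Theorem~\ref{thm:classical} as an input.

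Theorem~\ref{thm:main}(2) is modeled on Levine's theorem \cite{Lev15} that the slice tower of the sphere realizes to the Adams--Novikov filtration. From that work we borrow the idea of applying slices to a cosimplicial $\MGL$-resolution. The particular resolution comes from the work of Hahn, Raksit and Wilson \cite{HRW} on the even filtration.

There are two other known relations between $\fil_\mot$ and motivic homotopy theory. First, one can manufacture a synthetic spectrum out of the already filtered $\THH$ \cite{HRW,AR}, and hence a $p$-complete cellular $\C$-motivic spectrum \cite{Pst}. In contrast, no topological input enters the definition of $\NHH(HA)$. Second, Binda, Park and {\O}stv{\ae}r \cite{BPO} relate a logarithmic slice filtration to the filtration on $p$-complete $\mathrm{TC}$, over perfect fields admitting resolution of singularities. There the ring is a test scheme, and $\A^1$-invariance is given up.

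\subsection{Outline of the paper and guide to the proof of Theorem~\ref{thm:main}}
In \S\ref{sec:nhh} we set up $\NHH$ and compare it with $\THH$. The argument then runs as follows.
\begin{enumerate}
\item In \S\ref{sec:sym} we identify the tensor of a smooth variety with the monoid algebra of $\N$: in characteristic zero it is the sum of the symmetric powers. As $\Sym^n\Gm\simeq\Gm$ for $n\ge1$, this is a Hochschild--Kostant--Rosenberg theorem. It is the geometric heart of the paper.
\item In \S\ref{subsec:regular} we deduce that $\NHH(R/Q)$ is \emph{even} whenever $Q\to R$ is a regular quotient of even normed spectra. To do so we make $Q$ and $R$ periodic and pass to effective covers. The periodicity class then degenerates them to Eilenberg--Mac Lane spectra, whose norms are determined by their multiplication.
\item On even spectra the slice filtration realizes to the double-speed Whitehead tower. In \S\ref{subsec:descent} we descend this statement to $\NHH(R)$.
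\item In \S\ref{sec:main} we conclude over $\Q$, and spread out using the cellularity results of \S\ref{app:tate}.
\end{enumerate}

\subsection{Notation and conventions}
Schemes are qcqs, and categories are $\infty$-categories. We write $\otimes$ for the smash product, $f_n$ for the $n$-effective cover and $s_n$ for the $n$-th slice. The category $\SH(S)^\veff$ is generated by smooth schemes under colimits and extensions. Objects of $\Sigma^{2n,n}\SH(S)^\veff$ are called \emph{very $n$-effective}.

We denote Spitzweck's spectrum \cite{Spi18} by $H\Z$, and put $HC=H\Z\otimes_\Z C$ for $C\in D(\Z)$. It is very effective and stable under base change. If $S$ is good, then $H\Z=s_0\1$ \cite[Theorem B.4]{BH}, and $\map(\Sigma^\infty_+U,HC)=C$ for $U\in\Sm_S$ connected. In this case $H\colon D(\Z)\to\SH(S)$ is fully faithful, and we put
\[ \sigma_nE=\map(S^{2n,n},s_nE)\in D(\Z). \]
Complex Betti realization is denoted by $\re$. It satisfies $\re HC=C$ \cite{Lev14} and $\re\MGL=\MU$.

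A ring map $B\to A$ is a \emph{regular quotient} if there is a family $(b_j)_{j\in J}$ in $B$ whose Koszul complex is a resolution of $A$. For evenly graded rings we ignore the grading in this definition.

\section{Normed Hochschild homology}\label{sec:nhh}

\subsection{Tensors}
Write $\NAlg(S)$ for the category of normed spectra over $\Sm_S$. We use the following facts.
\begin{itemize}
\item[(N1)] $\NAlg(S)$ is presentable. The forgetful functor to $\SH(S)$ is monadic and preserves sifted colimits. The forgetful functor to commutative algebras preserves all colimits \cite[Proposition 7.6]{BH}.
\item[(N2)] The free functor is $\NSym=\bigoplus_nD_n$, where $D_n$ is the motivic extended power \cite[\S16.4]{BH}, \cite{BEH21}. The functor $D_n$ preserves sifted colimits, effective spectra and very effective spectra. It sends $\Sigma^{2m,m}\Sigma^\infty_+X$ to the Thom spectrum of $m$ times the permutation bundle on the geometric Borel construction $(X^n\times\mathbb E\Sigma_n)/\Sigma_n$.
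\item[(N3)] For any morphism $g$ of schemes, $g^*\dashv g_*$ lifts to normed spectra, and $g^*$ commutes with $\NSym$ \cite[Proposition 7.6]{BH}, \cite[Appendix B]{BEHb}.
\item[(N4)] The functor $f_0$ lifts to a right adjoint of the inclusion of effective normed spectra. On effective normed spectra, $s_0$ lifts to a localization onto those $E$ with $f_1E=0$ \cite[\S13.1]{BH}.
\item[(N5)] The map $\MGL\to\mathrm{PMGL}=\bigoplus_{n\in\Z}\Sigma^{2n,n}\MGL$ is a map of normed spectra \cite[Theorem 16.19]{BH}. So is $\MGL\to s_0\MGL=H\Z$ over $\Q$, by (N4).
\end{itemize}

\begin{definition}[{cf.\ \cite[\S2.1]{BBDO}}]
For $q\colon X\to S$ smooth, let $X\odot(-)$ be the left adjoint of the endofunctor $E\mapsto E^X=q_*q^*E$ of $\NAlg(S)$. For a map $P\to R$ of normed spectra put
\[ \NHH(R)=\Gm\odot R,\qquad \NHH(R/P)=\NHH(R)\otimes_{\NHH(P)}P. \]
\end{definition}

The maps $S\xrightarrow{1}\Gm\to S$ make $\NHH(R)$ an augmented $R$-algebra. Since $\Gm\odot(-)$ preserves colimits, any map $P\to P'$ gives
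\begin{equation}\label{eq:bc}
\NHH(R/P)\otimes_PP'\simeq\NHH(R\otimes_PP'/P').
\end{equation}
By adjunction $X\odot\NSym(E)\simeq\NSym(\Sigma^\infty_+X\otimes E)$. The monadic resolution of $R$ therefore gives
\begin{equation}\label{eq:res}
X\odot R\simeq\bigl|\NSym(\Sigma^\infty_+X\otimes\NSym^\bullet R)\bigr|.
\end{equation}
It follows that $X\odot(-)$ commutes with base change, and that it preserves effective and very effective objects.

\begin{lemma}\label{lem:aug}
Let $P\in\NAlg(\Q)$ be very effective, and let $J_P$ be the fiber of $\NHH(P)\to P$.
\begin{enumerate}
\item $J_P$ is very effective and $1$-effective.
\item $J_\MGL\in\Sigma\SH(\Q)^\veff$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) As a retract of $\NHH(P)$, the spectrum $J_P$ is very effective. Let $E$ be an effective normed spectrum with $f_1E=0$. Then $E^\Gm\simeq E\oplus\Sigma^{-1,-1}E$ has effective cover $E$. By (N4) we get $\Map(\NHH(P),E)\simeq\Map(P,E)$. Hence $s_0\NHH(P)\simeq s_0P$, and $s_0J_P=0$.

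(2) The cofiber of $\1\to\MGL$ is built from cells $S^{2d,d}$ with $d\ge1$, so the fiber is very effective. The \v Cech nerve $C_\bullet$ of $\1\to\MGL$ is thus a simplicial very effective normed spectrum. It has $C_0=\1$ and realization $\MGL$. So $\NHH(\MGL)=|\NHH(C_\bullet)|$, and the skeletal filtration shows that $\NHH(\MGL)/\1\in\Sigma\SH(\Q)^\veff$. Finally, $J_\MGL$ is the cofiber of $\MGL/\1\to\NHH(\MGL)/\1$.
\end{proof}

\subsection{Betti realization}
We use Ayoub's symmetric monoidal realization from $\SH(X)$ to sheaves of spectra on $X(\C)$. It commutes with pullback and with projective pushforward \cite{Ayo}.

\begin{proposition}\label{prop:betti}
For $X\in\Sm_\C$ and $R\in\NAlg(\C)$ there is a natural equivalence of $\mathcal E_\infty$-rings $X(\C)\otimes\re R\simeq\re(X\odot R)$. In particular $\re\NHH(R/P)\simeq\THH(\re R/\re P)$.
\end{proposition}
\begin{proof}
The unit of the adjunction is a map $q^*R\to q^*(X\odot R)$ of commutative algebras in $\SH(X)$. It realizes to an $X(\C)$-indexed family of maps $\re R\to\re(X\odot R)$, which defines the comparison map.

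Both sides preserve sifted colimits in $R$, so we may take $R$ free. It is then enough to show, for all $E\in\SH(\C)$, that the map from the free $\mathcal E_\infty$-ring on $\re E$ to $\re\NSym(E)$ is an equivalence. Every $E$ is a filtered colimit of spectra $\Sigma^{-2m,-m}\Sigma^\infty Y$, and every pointed motivic space $Y$ is a sifted colimit of objects $U_+$ with $U$ smooth. So we may take $E=\Sigma^{-2m,-m}\Sigma^\infty_+U$. The claim now follows from (N2), because $\mathbb E\Sigma_n(\C)$ is a contractible free $\Sigma_n$-space.
\end{proof}

\subsection{Constant normed spectra}
Let $\Cor$ be the category of smooth $S$-schemes and spans $U\leftarrow W\to Y$ with $W\to U$ finite \'etale. Let $\mathcal P_\Sigma(\Cor)$ be its category of product-preserving presheaves, and $h_Y$ the presheaf represented by $Y$. For $E\in\NAlg(S)$, the norms of $E$ make $\Omega^\infty E$ an object of $\mathcal P_\Sigma(\Cor)$ \cite[\S7.2]{BH}. We denote the left adjoint of this functor by $F\mapsto\1[F]$.

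The underlying commutative algebra of $\1[F]$ is $\Sigma^\infty_+F$. Indeed, both sides preserve sifted colimits. For $F=h_Y$ we have $\1[F]=\NSym(\Sigma^\infty_+Y)$, and $h_Y$ is the sum of the quotient stacks $[Y^n/\Sigma_n]$, so the claim is (N2).

The constant sheaf $\N$ lies in $\mathcal P_\Sigma(\Cor)$, with transfers given by summing over geometric fibers. We put $\1[x]=\1[\N]$. For a set $I$, we let $\1[x_I]$ be the coproduct of $I$ copies of $\1[x]$. Call a normed spectrum \emph{constant} if its underlying spectrum is $HA$ for an abelian group $A$.

\begin{lemma}\label{lem:constant}
Let $S$ be good.
\begin{enumerate}
\item If $E$ is constant and $A=\pi_{0,0}E$, then $\Map_{\NAlg}(\1[x_I],E)$ is the set $A^I$.
\item The functor $A\mapsto HA$ lifts to a colimit-preserving functor from animated commutative rings to normed $H\Z$-algebras. It identifies ordinary rings with constant normed spectra.
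\end{enumerate}
\end{lemma}
\begin{proof}
(1) The presheaf $\Omega^\infty E$ is the sheaf of locally constant $A$-valued functions. The norm along a split cover is the product. Norms commute with base change, and pullback of functions along a surjection is injective. Hence every norm is the product over geometric fibers. Maps $\N\to\Omega^\infty E$ are therefore the same as monoid homomorphisms $\N\to(A,\cdot)$.

(2) The normed spectrum $s_0\1[x_I]=H\Z\otimes\1[x_I]$ is constant, with ring $\Z[x_I]$. By (1) and (N4), its maps to $E$ are the ring maps $\Z[x_I]\to A$. For finite $I$ these objects thus span a copy of the category of finitely generated polynomial rings, closed under finite coproducts of normed $H\Z$-algebras. Extending by sifted colimits gives the functor. It satisfies $\Map(HB,E)=\Map(B,A)$ for every animated ring $B$. Taking $B=A$ yields an equivalence $HA\to E$.
\end{proof}

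In particular the normed structure on $HA$ is unique for discrete $A$, so it agrees with that of \cite{BH}. The functor is compatible with base change between good schemes. Over an arbitrary scheme we define $HA$ by pullback from $\Z$.

\section{Symmetric powers}\label{sec:sym}

In this section the base is a field $k$ of characteristic zero. Let $G$ be a finite group and $V$ a smooth quasi-projective $G$-scheme. We write $a(V)$ for the quotient of $V$ by $G$ in \'etale sheaves of sets on $\Sm_k$. We write $b(V)$ for the presheaf on $\Sm_k$ represented by the quotient scheme $V/G$. There is a natural map $a(V)\to b(V)$, which is rarely surjective.

\begin{proposition}\label{prop:etale-sym}
For $X$ smooth and quasi-projective there is a natural equivalence of commutative algebras $X\odot\1[x]\simeq\Sigma^\infty_+\coprod_{n\ge0}a(X^n)$, where $\Sigma_n$ permutes the factors of $X^n$.
\end{proposition}
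\begin{proof}
The endofunctor $F\mapsto F(X\times-)$ of $\mathcal P_\Sigma(\Cor)$ has a left adjoint $X\odot(-)$, which sends $h_Y$ to $h_{X\times Y}$. Comparing right adjoints gives $X\odot\1[F]\simeq\1[X\odot F]$. So we must compute $X\odot\N$.

For $U\in\Sm_k$, let $\mathcal W(U)$ be the category of finite \'etale $U$-schemes $W$ equipped with a map to $X$. Transfers make $W\mapsto F(W)$ a covariant functor on it. The spans $U\leftarrow W\to X\times W$ and the unit of the adjunction give a map
\[ \colim_{W\in\mathcal W(U)}F(W)\to(X\odot F)(U). \]
We claim that it is an equivalence. Both sides preserve sifted colimits, so we may take $F=h_Y$. The source is then the classifying space of the category of diagrams $Y\leftarrow W'\to W\to X$, with $W'\to W$ a map of finite \'etale $U$-schemes. Morphisms are required to be invertible on $W'$. Forgetting $W$ is a functor to the groupoid $h_{X\times Y}(U)$. It has the left adjoint given by $W=W'$, which proves the claim.

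Now let $F=\N$, and let $U$ be connected, with universal pro-finite-\'etale cover $\widetilde U$ and fundamental group $\pi$. Put $\Xi=X(\widetilde U)$, a discrete $\pi$-set. By Galois theory, $(X\odot\N)(U)$ is the classifying space of the following category. An object is a finite $\pi$-set $W$ with an equivariant map $\phi\colon W\to\Xi$ and an invariant function $m\colon W\to\N$. A morphism is an equivariant map $g$ over $\Xi$ with $g_*m=m'$.

This category is a disjoint union over the possible values of $z=\phi_*m$, which are the invariant finitely supported functions $\Xi\to\N$. The natural zigzag
\[ (W,m)\leftarrow(\operatorname{supp}m,m)\to(\operatorname{supp}z,z) \]
contracts each piece. Hence $(X\odot\N)(U)$ is the set $\coprod_n(\Xi^n/\Sigma_n)^\pi$, with its evident addition. It maps naturally to the sections of $\coprod_na(X^n)$ over $U$. When $U$ is henselian local, $\widetilde U$ is its strict henselization and this map is bijective. So it is a Nisnevich-local equivalence.
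\end{proof}

\begin{proposition}\label{prop:quotients}
The map $\Sigma^\infty_+a(V)\to\Sigma^\infty_+b(V)$ is an equivalence in $\SH(k)$.
\end{proposition}
\begin{proof}
Let $c(V)$ be the cofiber. We first show that $c$ extends to a colimit-preserving functor on the $G$-equivariant motivic homotopy category of \cite{Hoy17}. Clearly $c(\emptyset)=0$. The functor $c$ is $\A^1$-invariant, since $a$ and $b$ commute with $(-)\times\A^1$.

Consider an equivariant Nisnevich square, given by an invariant open $O\subset V$ and an \'etale map $W\to V$ which is an isomorphism over $V\setminus O$. Suppose first that $W\to V$ preserves the stabilizers of geometric points. Then $W/G\to V/G$ is \'etale and $W=V\times_{V/G}W/G$ \cite[Expos\'e V, \S2]{SGA}. The quotient schemes thus form a Nisnevich square, and $b$ takes our square to a pushout of Nisnevich sheaves. Moreover $a$ of the square is the pullback of $b$ of the square along $a(V)\to b(V)$, so it is a pushout too.

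In general, let $W'\subset W$ be the locus where stabilizers are preserved. It is open, since $W^g$ is open and closed in the preimage of $V^g$ for each $g\in G$. It contains the preimage of $V\setminus O$. The previous case applies to the cover of $W$ by $W'$ and $W\times_VO$, and to the cover of $V$ by $W'$ and $O$. By pasting, $c$ sends the original square to a pushout.

Over an affine $G$-scheme, a torsor under an equivariant vector bundle has an equivariant section, by averaging. By Zariski descent and $\A^1$-invariance, $c$ therefore inverts the projections of all such torsors. This gives the desired extension.

Equivariant purity \cite[Theorem 3.23]{Hoy17} now implies the following. If $Z\subset V$ is a smooth invariant closed subscheme with normal bundle $N$, then
\begin{equation}\label{eq:purity}
c(V)/c(V\setminus Z)\simeq c(N)/c(N\setminus Z).
\end{equation}

We prove $c(V)=0$ by induction on the set $\mathcal F(V)$ of subgroups $K\subset G$ with $V^K\ne\emptyset$. If this set is empty, so is $V$. Otherwise choose $K$ maximal in it. Then $Z=G\cdot V^K\cong G\times_{N_GK}V^K$ is smooth, and $N_GK/K$ acts freely on $V^K$. Hence $a(Z)=b(Z)$, and $c(N)\simeq c(Z)=0$. The group $K$ has no nonzero fixed vector in $N|_{V^K}$. So both $\mathcal F(V\setminus Z)$ and $\mathcal F(N\setminus Z)$ lie in $\mathcal F(V)\setminus\{K\}$. We conclude by induction and \eqref{eq:purity}.
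\end{proof}

Thus $X\odot\1[x]\simeq\bigoplus_n\Sigma^\infty_+\Sym^nX$. We regard $\1$ as a $\1[x]$-algebra via $\N\to0$, that is, via $x\mapsto1$.

\begin{corollary}\label{cor:hkr}
The $\1[x]$-module $\NHH(\1[x])$ is free on $1$ and a class $dx$ of bidegree $(1,1)$. The spectrum $\NHH(\1/\1[x])$ has an exhaustive increasing filtration with quotients $S^{2n,n}$, $n\ge0$.
\end{corollary}
\begin{proof}
Let $dx$ be the inclusion of the summand $S^{1,1}$ of $\Sigma^\infty_+\Sym^1\Gm$. For $n\geq 1$, the classes $x^n$ and $x^{n-1}dx$ together give the stabilization of the map
\[ \Gm\to\Sym^n\Gm,\qquad z\mapsto[z]+(n-1)[1]. \]
This is a section of the product map $\Sym^n\Gm\cong\A^{n-1}\times\Gm\to\Gm$, hence a motivic equivalence. The first claim follows.

The augmented algebra $C=\NHH(\1[x])\otimes_{\1[x]}\1$ therefore has augmentation ideal $S^{1,1}$. We have $C\otimes_{\NHH(\1[x])}\1[x]\simeq\1$, so
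\[ \NHH(\1/\1[x])=\1\otimes_{\NHH(\1[x])}\1[x]\simeq\1\otimes_C\1. \]
The skeletal filtration of this bar construction has quotients $(\Sigma S^{1,1})^{\otimes n}$.
\end{proof}

\section{Even spectra and descent}\label{sec:even}

Throughout this section the base is $\Q$.

\subsection{Even spectra}
\begin{definition}
A spectrum $E\in\SH(\Q)$ is \emph{even} if, for every $n\in\Z$, the spectrum $f_nE$ is very $n$-effective and $s_nE\simeq\Sigma^{2n,n}HC$ for an abelian group $C$.
\end{definition}

Even spectra are closed under extensions, sums, filtered colimits, retracts and $\Sigma^{2m,m}$ for $m\in\Z$. The spectrum $HC$ is even for every abelian group $C$. So is $\MGL$: by the Hopkins--Morel theorem \cite{Hoy15} and \cite[Theorem 4.7 and its proof]{Spi10}, we have $s_n\MGL\simeq\Sigma^{2n,n}H(\MU_{2n})$, and $f_n\MGL$ is a colimit of copies of $\Sigma^{2d,d}\MGL$ with $d\ge n$.

\begin{lemma}\label{lem:whitehead}
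If $E$ is even, then $\re f_\bullet E\simeq\tau_{\ge2\bullet}\re E$ naturally. Moreover $\re E$ has homotopy only in even degrees, and $\sigma_nE=\pi_{2n}\re E$.
\end{lemma}
\begin{proof}
The spectrum $\re f_nE$ is $2n$-connective. The cofiber of $\re f_nE\to\re E$ is a filtered colimit of finite extensions of the spectra $(\sigma_jE)[2j]$ with $j<n$. So it is $(2n-2)$-truncated.
\end{proof}

\subsection{Regular quotients}\label{subsec:regular}
\begin{lemma}\label{lem:regular}
If $B\to A$ is a regular quotient of commutative rings, then $\NHH(HA/HB)$ is even.
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:constant} to define $\1[x_J]\to HB$ by $x_j\mapsto1+b_j$. Then $HA\simeq HB\otimes_{\1[x_J]}\1$ as normed $HB$-algebras. The structure map $\1[x_J]\to\NHH(\1/\1[x_J])$ factors through $\1$. So \eqref{eq:bc} gives
\[ \NHH(HA/HB)\simeq HA\otimes\NHH(\1/\1[x_J])\simeq HA\otimes\bigotimes_{j\in J}\NHH(\1/\1[x]). \]
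By Corollary~\ref{cor:hkr}, tensoring with each factor preserves evenness. An infinite tensor product is a filtered colimit of finite ones.
\end{proof}

\begin{theorem}\label{thm:even}
Let $Q\to R$ be a map of even normed $\MGL$-algebras such that $\pi_*\re Q\to\pi_*\re R$ is a regular quotient. Then $\NHH(R/Q)$ is even.
\end{theorem}
\begin{proof}
Put $Q'=Q\otimes_\MGL\mathrm{PMGL}$ and $R'=R\otimes_\MGL\mathrm{PMGL}$. These are even normed spectra, and they contain a unit $\beta$ of bidegree $(2,1)$. By \eqref{eq:bc} we have $\NHH(R'/Q')\simeq\bigoplus_n\Sigma^{2n,n}\NHH(R/Q)$. It thus suffices to prove that $\NHH(R'/Q')$ is even.

By (N4), $f_0Q'\to f_0R'$ is a map of normed spectra. Both are very effective, hence so is
\[ M=\NHH(f_0R'/f_0Q'). \]
The class $\beta$ lifts to $f_0Q'$. Multiplication by $\beta^m$ identifies $\Sigma^{2m,m}f_0Q'$ with $f_mQ'$, and likewise for $R'$. As modules over $f_0Q'$ we therefore have $f_0Q'/\beta\simeq s_0Q'$ and $f_0Q'[\beta^{-1}]\simeq Q'$, and the same holds for $R'$. It follows that the natural maps of normed spectra
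\[ f_0R'\otimes_{f_0Q'}s_0Q'\to s_0R',\qquad f_0R'\otimes_{f_0Q'}Q'\to R' \]
are equivalences. By \eqref{eq:bc},
\[ M/\beta\simeq\NHH(s_0R'/s_0Q'),\qquad M[\beta^{-1}]\simeq\NHH(R'/Q'). \]

The normed spectra $s_0Q'$ and $s_0R'$ are constant. By Lemma~\ref{lem:whitehead}, their rings are $\pi_0\re Q'\cong\pi_*\re Q$ and $\pi_0\re R'\cong\pi_*\re R$. Lemmas~\ref{lem:constant} and \ref{lem:regular} now show that $M/\beta$ is even. Hence $M/\beta^m$ is even for all $m\geq1$.

Fix $n$ and choose $m>\max(n,0)$. The fiber $\Sigma^{2m,m}M$ of $M\to M/\beta^m$ is very $m$-effective. So $s_nM\simeq s_n(M/\beta^m)$, and the cofiber sequence
\[ \Sigma^{2m,m}M\to f_nM\to f_n(M/\beta^m) \]
shows that $f_nM$ is very $n$-effective. Thus $M$ is even, and so is $M[\beta^{-1}]=\colim_m\Sigma^{-2m,-m}M$.
\end{proof}

\subsection{Descent}\label{subsec:descent}
We recall the even filtration of \cite[\S2]{HRW}. For an $\mathcal E_\infty$-ring $B$ it is
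\[ \fil^\bullet_\ev B=\lim_{B\to C}\tau_{\ge2\bullet}C, \]
where $C$ ranges over $\mathcal E_\infty$-rings with even homotopy. A map $B\to B'$ is \emph{evenly faithfully flat} if for every such $B\to C$, the ring $C\otimes_BB'$ has even homotopy, faithfully flat over $\pi_*C$. In that case $\fil_\ev B$ is the totalization of $\fil_\ev$ of the Amitsur complex of $B\to B'$ \cite[\S2.2]{HRW}.

\begin{definition}
Let $R\in\NAlg(\Q)$ be very effective and even. A \emph{presentation} of $R$ is a normed map $P=\MGL\otimes\1[x_I]\to R$ such that $\MU_*[x_I]\to\pi_*\re R$ is a regular quotient.
\end{definition}

\begin{theorem}\label{thm:descent}
Let $P\to R$ be a presentation.
\begin{enumerate}
\item There is an equivalence $\re f_\bullet\NHH(R)\simeq\fil^\bullet_\ev\THH(\re R)$ of filtered $\re R$-modules, natural in the presentation.
\item If $P=\MGL$, then $f_{2m}\NHH(R)$ is $m$-connective in the homotopy $t$-structure, for every $m\geq0$.
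\end{enumerate}
\end{theorem}
\begin{proof}
Put $M=\NHH(R)$ and $M^j=\NHH(R/P^{\otimes j+1})$. Since $\NHH$ preserves coproducts, $M^\bullet$ is the Amitsur complex of $M\to M^0=M\otimes_{\NHH(P)}P$.

Each $M^j$ is even. Indeed, $Q=P^{\otimes j+1}$ is a sum of spectra $\Sigma^{2d,d}\MGL$, and $\pi_*\re Q$ is a polynomial ring over $\pi_*\re P$. For each new variable $y$, choose $g\in\pi_*\re P$ with the same image in $\pi_*\re R$. Adjoining the elements $y-g$ to the given sequence shows that $\pi_*\re Q\to\pi_*\re R$ is a regular quotient. So Theorem~\ref{thm:even} applies.

Let $K=M\otimes_{\NHH(P)}J_P$ be the fiber of $M\to M^0$. The fiber of $M\to\Tot_mM^\bullet$ is $K_m=K^{\otimes_M(m+1)}$ \cite[Proposition 2.14]{MNN}. As $\Tot_m$ is a finite limit, we have cofiber sequences
\begin{equation}\label{eq:tot}
f_nK_m\to f_nM\to\Tot_mf_nM^\bullet.
\end{equation}

(1) By Lemma~\ref{lem:aug}(1), $K_m$ is $(m+1)$-effective, so $f_nK_m=K_m$ for $m\ge n$. The spectrum $\re J_P$ is the fiber of $\THH(\re P)\to\re P$, so it is $1$-connective. Hence $\re K_m$ is $(m+1)$-connective. Realize \eqref{eq:tot} and pass to the limit over $m$. By Lemma~\ref{lem:whitehead} and Proposition~\ref{prop:betti} we obtain
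\[ \re f_nM\simeq\Tot\,\re f_nM^\bullet\simeq\Tot\,\tau_{\ge2n}\THH(\re R/(\re P)^{\otimes\bullet+1}), \]
compatibly for all $n$.

The right side is $\fil^n_\ev\THH(\re R)$, provided that $\THH(\re P)\to\re P$ is evenly faithfully flat. This is known \cite[\S4.2]{HRW}, and we recall the reason. The ring $\pi_*\THH(\MU[x_I])$ is exterior over $\MU_*[x_I]$ on classes of odd degree. These map to zero in any ring $C$ with even homotopy. The Tor spectral sequence for $C\otimes_{\THH(\re P)}\re P$ thus starts with a divided power algebra over $\pi_*C$ on even classes. It collapses, and the abutment is even, free and nonzero if $C\neq0$.

(2) By Lemma~\ref{lem:aug}(2), $K_m$ is $(m+1)$-connective. Over a perfect field the functors $f_n$ preserve connectivity in the homotopy $t$-structure \cite[Proposition 4]{Bac}. So $f_nK_m$ is $(m+1)$-connective for all $n$. Each $f_nM^j$ is very $n$-effective, hence $n$-connective, so $\Tot_mf_nM^\bullet$ is $(n-m)$-connective. Now take $n=2m$ in \eqref{eq:tot}.
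\end{proof}

\begin{example}\label{ex:ku}
The identity of $\MGL$ is a presentation. So is the normed orientation $\MGL\to\mathrm{kgl}$ of \cite{Shi}. Hence the slice filtrations on $\NHH(\MGL)$ and $\NHH(\mathrm{kgl})$ realize to the motivic filtrations of \cite{HRW} on $\THH(\MU)$ and $\THH(\mathrm{ku})$.
\end{example}

\section{Slices and the motivic B\"okstedt theorem}\label{sec:main}

\subsection{The slices}
For an animated ring $A$, we define $\fil^\bullet_\mot\THH(A)$ by left Kan extension of $\fil^\bullet_\ev\THH$ from finitely generated polynomial rings over $\Z$. By \cite[\S5]{HRW} and \cite[\S\S6.2, 6.4]{BL}, this is the filtration of Morin and Bhatt--Lurie. For quasisyntomic $A$ its $p$-completion is the filtration of \cite{BMS}. The latter is a quasisyntomic sheaf, equal to $\tau_{\ge2\bullet}\THH(A;\Z_p)$ on quasiregular semiperfectoid rings. On those rings $\THH(A;\Z_p)$ has even homotopy.

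\begin{theorem}\label{thm:slices}
Parts (1) and (2) of Theorem~\ref{thm:main} hold.
\end{theorem}
\begin{proof}
First let $S=\Spec\,\Q$, and let $A$ be a finitely generated polynomial ring. Using Lemma~\ref{lem:constant} and (N5), define
\[ \MGL\otimes\1[x_a:a\in A]\to HA,\qquad x_a\mapsto a. \]
This is functorial in $A$. It is a presentation, because $\MU_*[x_a:a\in A]$ is a polynomial ring over $\Z$ in which some of the variables map to polynomial generators of $A$. Theorem~\ref{thm:descent}(1) gives a natural $\Z$-linear equivalence
\[ \re f_\bullet\NHH(HA)\simeq\fil^\bullet_\mot\THH(A). \]
Both sides preserve sifted colimits in $A$, so this extends to all animated rings. By Corollary~\ref{cor:cell}, $\NHH(HA)$ is a Tate spectrum in the sense of \S\ref{app:tate}. By Lemma~\ref{lem:tate}, its $n$-th slice is therefore $\Sigma^{2n,n}H\sigma_n$, where $\sigma_n[2n]\simeq\re s_n\NHH(HA)\simeq\gr^n_\mot\THH(A)$.

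For general $S$, let $S_0$ be obtained from $\Spec\,\Z$ by inverting the primes that are invertible on $S$. Then $\NHH(HA)$ is Tate over $S_0$, by Corollary~\ref{cor:cell}. Apply Lemma~\ref{lem:tate} to the morphisms $S\to S_0\leftarrow\Spec\,\Q$.
\end{proof}

\subsection{Prismatic cohomology}
\begin{construction}
Let $\pi\colon\PP^j\to S$ be the projection, and let $L_j=\A^{j+1}\setminus0\to\PP^j$ be the tautological $\Gm$-torsor. For $R\in\NAlg(S)$, form $L_j\odot\pi^*R\in\NAlg(\PP^j)$ and put
\[ \NTC^-_j(R)=\pi_*(L_j\odot\pi^*R). \]
This commutes with base change in $S$. The torsor $L_j$ restricts to $L_{j-1}$ on $\PP^{j-1}$, and it is trivial on the complement $u\colon\A^j\to\PP^j$. Since $\pi_*u_!(\pi u)^*\simeq\Sigma^{-2j,-j}$, localization gives natural cofiber sequences
\begin{equation}\label{eq:tc}
\Sigma^{-2j,-j}\NHH(R)\to\NTC_j^-(R)\to\NTC^-_{j-1}(R),\qquad\NTC^-_{-1}(R)=0.
\end{equation}
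\end{construction}

Over $\C$, the realization of $L_j\odot\pi^*R$ is a local system of $\mathcal E_\infty$-rings on $\C\PP^j$. As in Proposition~\ref{prop:betti}, it receives a map from the fiberwise tensor $L_j(\C)\otimes\re R$. By that proposition this map is an equivalence on stalks. Hence the tower $\re\NTC^-_j(R)$ is the skeletal tower $\Gamma(\C\PP^j,\THH(\re R))$ for the homotopy fixed points of the circle action.

\begin{theorem}\label{thm:prismatic}
Under the assumptions of Theorem~\ref{thm:main}, the spectrum $\NTC_j^-(HA)$ is Tate. If $A$ is $p$-complete quasisyntomic, then
\[ \bigl(\sigma_n\NTC^-_j(HA)\bigr)^\wedge_p\simeq\Nyg^{\ge n}\Pri_A\{n\}\big/\Nyg^{\ge n+j+1}\Pri_A\{n\}, \]
naturally in $A$ and $j$. Consequently Theorem~\ref{thm:main}(3) holds.
\end{theorem}
\begin{proof}
The first claim follows from \eqref{eq:tc} and Corollary~\ref{cor:cell}. As in the previous proof, we may then assume that $S=\Spec\,\Q$. Put
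\[ F^n(A)=\bigl(\re f_n\NTC_j^-(HA)\bigr)^\wedge_p. \]
By \eqref{eq:tc} and Theorem~\ref{thm:slices}, $F^n(A)$ has a natural finite filtration with quotients $\fil^{n+i}_\mot\THH(A;\Z_p)[-2i]$ for $0\le i\le j$. So $F^n$ is a quasisyntomic sheaf.

Suppose that $A$ is quasiregular semiperfectoid, and put $Y=\Gamma(\C\PP^j,\THH(A;\Z_p))$. The same filtration shows that $F^n(A)$ is $2n$-connective and that the cofiber of $F^n(A)\to Y$ is $(2n-2)$-truncated. Hence $F^n(A)/F^{n+1}(A)\simeq(\pi_{2n}Y)[2n]$.

The homotopy fixed point spectral sequence for $\mathrm{TC}^-(A;\Z_p)$ degenerates by evenness. So $\pi_{2n}Y$ is the quotient of $\pi_{2n}\mathrm{TC}^-(A;\Z_p)$ by the $(j+1)$-st step of the abutment filtration. By \cite[Theorem 1.12 and \S7]{BMS}, this filtered group is $\Nyg^{\ge n+\bullet}\Pri_A\{n\}$. This proves the formula for quasiregular semiperfectoid rings.

These rings form a basis of the quasisyntomic site \cite[Proposition 4.31]{BMS}, and both sides are sheaves. So the formula holds in general. The statement about the limit over $j$ is the completeness of the Nygaard filtration on $\Pri_A\{n\}$.
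\end{proof}

\subsection{Periodicity}
The unit $R\to\NHH(R)^\Gm$ gives a map $\Sigma^\infty_+\Gm\otimes R\to\NHH(R)$. Restricting to the reduced summand and extending $R$-linearly, we obtain
\[ d\colon\Sigma^{1,1}R\otimes R\to\NHH(R). \]
Let $\tau_0\in\pi_{1,0}(H\F_p\otimes H\F_p)$ be the class dual to the Bockstein, defined over $\Z[1/p]$ \cite[Theorem 11.24]{Spi18}. Following \cite{BBDO}, put $\mu=d\tau_0\in\pi_{2,1}\NHH(H\F_p)$. By the construction in Proposition~\ref{prop:betti}, $\re\mu$ is the suspension of the classical $\tau_0$. This is a generator of $\pi_2\THH(\F_p)$.

\begin{theorem}\label{thm:bokstedt}
Let $p$ be invertible on the scheme $S$. The powers of $\mu$ define an equivalence
\[ \phi\colon H\F_p[\mu]=\bigoplus_{n\ge0}\Sigma^{2n,n}H\F_p\to\NHH(H\F_p). \]
\end{theorem}
\begin{proof}
By base change we may assume that $S=\Spec\,\Z[1/p]$. The cofiber $N$ of $\phi$ is a cellular $H\Z$-module, by Corollary~\ref{cor:cell}. By Lemma~\ref{lem:conservative} we may therefore assume that $S=\Spec\,\Q$.

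The map $\MGL\to H\F_p$ is a presentation, and $\THH(\F_p)$ has even homotopy. So Theorem~\ref{thm:descent}(1) identifies $\re f_n\NHH(H\F_p)$ with the $2n$-connective cover of $\THH(\F_p)$. The source of $\phi$ is even, so by Lemma~\ref{lem:whitehead} we get $\re f_n\phi=\tau_{\geq2n}\re\phi$. This is an equivalence by Theorem~\ref{thm:classical}. Hence $(\sigma_nN)[2n]\simeq\re s_nN=0$, and all slices of $N$ vanish by Lemma~\ref{lem:tate}.

Since $N$ is effective, it follows that $N\simeq f_{2m}N$ for all $m\geq0$. By Theorem~\ref{thm:descent}(2), $f_{2m}\NHH(H\F_p)$ is $m$-connective, and clearly so is $f_{2m}H\F_p[\mu]$. Thus $N$ is $m$-connective for every $m$. The homotopy $t$-structure over a field is nondegenerate, so $N=0$.
\end{proof}

\begin{corollary}\label{cor:Z}
Over any $\Q$-scheme there is an equivalence of $H\Z$-modules
\[ \NHH(H\Z)\simeq H\Z\oplus\bigoplus_{n\ge2}\Sigma^{2n-1,n}H\Z/n. \]
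\end{corollary}
\begin{proof}
We may work over $\Q$. Put $M=\NHH(H\Z)$. For $n\ge1$ we have $\gr^n_\mot\THH(\Z)\simeq(\Z/n)[2n-1]$ \cite[\S6.4]{BL}. So the displayed summands are the slices of $M$, by Theorem~\ref{thm:slices}. Theorem~\ref{thm:descent}(2) applies to the presentation $\MGL\to H\Z$. Together with the form of the slices, it shows that $f_{n+1}M$ is $n$-connective for $n\ge0$. Hence $\pi_{2n-1,n}$ and $\pi_{2n,n}$ of $\Sigma f_{n+1}M$ vanish, and the module map $s_nM\to\Sigma f_{n+1}M$ is null. We obtain a map $\bigoplus_ns_nM\to M$ inducing an equivalence on slices. Its cofiber vanishes as in the previous proof.
\end{proof}

\appendix
\section{Tate spectra and cellularity}\label{app:tate}

Let $S$ be good. We call $E\in\SH(S)$ \emph{Tate} if it lies in the localizing subcategory generated by the $\Sigma^{0,n}H\Z$ for $n\in\Z$. A module over a motivic ring spectrum $R$ is \emph{cellular} if it lies in the localizing subcategory of modules generated by the $\Sigma^{2n,n}R$. Cellular $H\Z$-modules are Tate.

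\begin{lemma}\label{lem:tate}
If $E$ is Tate, then $s_nE\simeq\Sigma^{2n,n}H\sigma_nE$ naturally. The formation of $f_nE$, $s_nE$ and $\sigma_nE$ commutes with base change along any morphism of good schemes.
\end{lemma}
\begin{proof}
All functors involved are exact and preserve sums. So it suffices to check that the natural comparison maps are equivalences for $E=\Sigma^{0,m}H\Z$. This holds because $H\Z$ is a $0$-slice over every good scheme.
\end{proof}

Let $\Lambda$ be either $\Q$, or $\Z_{(p)}$ for a prime $p$ invertible on $S$. Put $H=H\Lambda$, which is a cellular spectrum \cite[Corollary 11.4]{Spi18}. Modules over $H$ form a normed category \cite[Proposition 7.6]{BH}, and the free normed $H$-algebra functor is $\bigoplus_nD_n^H$. The $D_n^H$ preserve sifted colimits and satisfy
\[ D_n^H(H\otimes E)\simeq H\otimes D_nE,\qquad D_n^H(M\oplus M')\simeq\bigoplus_iD_i^HM\otimes_HD^H_{n-i}M'. \]
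The following is a $p$-local variant of a result in \cite[\S3]{BEHb}.

\begin{proposition}\label{prop:cell}
Each $D_n^H$ preserves cellular $H$-modules.
\end{proposition}
\begin{proof}
We use induction on $n$, the cases $n\le1$ being trivial. Let $\mathcal G$ be the class of cellular $M$ such that $D_n^HM$ is cellular. It is closed under finite sums and sifted colimits, hence under all colimits.

It is also closed under desuspension. To see this, write $\Sigma M=|M^{\oplus\bullet}|$. The skeletal filtration of $D_n^H(\Sigma M)$ is finite, with quotients
\[ \Sigma^r\bigoplus_{n_1+\dots+n_r=n,\ n_i\ge1}D^H_{n_1}M\otimes_H\dots\otimes_HD^H_{n_r}M,\qquad1\le r\le n. \]
For cellular $M$, those with $r\ge2$ are cellular by induction. The one with $r=1$ is $\Sigma D_n^HM$.

It remains to show that $\Sigma^{2m,m}H\in\mathcal G$. By (N2) and the Thom isomorphism, this means that $H\otimes\Sigma^\infty_+B_\et\Sigma_n$ is cellular.

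Let $Y\to X$ be finite \'etale of degree $e$, with $X\in\Sm_S$. The transfer followed by the projection is an endomorphism of $H\otimes\Sigma^\infty_+X$. It is multiplication by an element of $H^{0,0}(X)$, and passing to a splitting cover shows that this element is $e$. Transfers commute with pullback, so this also applies to the ind-smooth model of $B_\et\Sigma_n$. By taking retracts, it is therefore enough to find a finite \'etale $Y\to B_\et\Sigma_n$ of degree invertible in $\Lambda$ such that $H\otimes\Sigma^\infty_+Y$ is cellular. There are three cases.
\begin{itemize}
\item If $n$ is invertible in $\Lambda$, take $Y=B_\et\Sigma_{n-1}$ and use induction.
\item If $n=p$, take $Y=B_\et\mu_p$, sending a torsor to its underlying cover. The degree is $(p-1)!$. This $Y$ is the complement of the zero section in $\mathcal O_{\PP^\infty}(-p)$, so the Gysin sequence gives cellularity.
\item If $n=pr$ with $r>1$, take $Y=B_\et(\Sigma_p\wr\Sigma_r)$. The degree is prime to $p$, and $H\otimes\Sigma^\infty_+Y\simeq D_r^HD_p^HH$ is cellular by induction.\qedhere
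\end{itemize}
\end{proof}

\begin{corollary}\label{cor:cell}
Let $S$ be good and $A$ an animated ring. If every prime is invertible on $S$ or in $A$, then $\NHH(HA)$ is a cellular $H\Z$-module.
\end{corollary}
\begin{proof}
Put $N=\NHH(HA)$, and let $H=H\Lambda$ be as above. By \eqref{eq:bc}, $H\otimes N$ is the $\Gm$-tensor of $H\otimes HA$ in normed $H$-algebras. The $H$-module $H\otimes HA$ is cellular, because $H$ is a cellular spectrum. Proposition~\ref{prop:cell} and the $H$-linear form of \eqref{eq:res} show that $H\otimes N$ is a cellular $H$-module. Hence so is every term of the bar resolution $N\otimes\Lambda\simeq|H^{\otimes\bullet+1}\otimes N|$. Thus $N\otimes\Lambda$ is a cellular $H\Z$-module.

If a prime $p$ is not invertible on $S$, then $N_{(p)}=N\otimes\Q$. So $N_{(p)}$ is cellular for every $p$. Cellularization preserves colimits. The cofiber of the cellularization map of $N$ therefore vanishes after localization at every prime, and is zero.
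\end{proof}

\begin{lemma}\label{lem:conservative}
Let $N$ be a cellular $H\Z$-module over $\Z[1/p]$ whose pullback to $\Q$ vanishes. Then $N=0$.
\end{lemma}
\begin{proof}
Pullback to the residue fields is jointly conservative \cite[Proposition B.3]{BH}. So we may work over $\Z_{(\ell)}$, with closed point $i$, and must show that $i^*N=0$. As $N$ vanishes on the generic point, the map $i^!N\to i^*N$ is an equivalence.

The functor $i^!$ preserves colimits and commutes with twists. Since $N$ is cellular, it follows that $i^!N\simeq i^!H\Z\otimes_{H\Z}i^*N$, and that our map is induced by $i^!H\Z\to i^*H\Z$. By purity, $i^!H\Z\simeq\Sigma^{-2,-1}H\Z$ as modules \cite[\S7]{Spi18}, \cite{FS}. The latter map is thus an element of $H^{2,1}(\F_\ell,\Z)=0$. So the equivalence $i^!N\to i^*N$ is null, and $i^*N=0$.
\end{proof}

\end{document}
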